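\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\renewcommand{\a}{\mathbf a}
\newcommand{\ab}{\overline{\mathbf a}}
\newcommand{\bb}{\overline{\mathbf b}}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\cu}{\square}
\newcommand{\pa}{\mathrm{par}}
\newcommand{\uL}{\underline L}
\DeclareMathOperator{\Err}{Err}
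\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal error estimates for parabolic equations]{Optimal error estimates in stochastic homogenization of parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rate of homogenization of the Cauchy-Dirichlet problem in a Lipschitz cylinder, for linear, uniformly parabolic equations with measurable, stationary coefficients of finite range of dependence in space and time. For data in $W^{1,p}_\pa$ with $2\le p<\infty$, the error is of order $\ep^{1-1/p}$. For Lipschitz data it is of order $\ep$, with no logarithmic correction in any dimension $d\ge2$. The estimates are uniform in the data and involve a single random length scale with tail $\exp(-ct^{2+d})$. Neither the rates nor the exponent $2+d$ can be improved. The proof is a renormalization argument for the homogenization commutator, followed by a duality argument.
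\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal summary of results}
This paper concerns the limit $\ep\to0$ in the problem
\begin{equation}\label{e.pde}
\partial_tu^\ep-\nabla\cdot(\a^\ep\nabla u^\ep)=F\ \text{ in }V:=I\times U,
\qquad u^\ep=f\ \text{ on }\partial_\sqcup V.
\end{equation}
Here $I$ is an interval, $U\subseteq\R^d$ is a bounded Lipschitz domain, $\partial_\sqcup V$ is the parabolic boundary, and $\a^\ep(t,x):=\a(t/\ep^2,x/\ep)$ for a stationary random field $\a$ with a finite range of dependence. The limit $u$ solves the same problem with a constant deterministic matrix $\ab$ in place of $\a^\ep$.

Armstrong, Bordas and Mourrat~\cite[Theorem 1.1 and Proposition 5.3]{ABM} proved that, for $F=0$, $f\in W^{1,p}_\pa(V)$ with $p>2$, and $s<2+d$, the error is at most a multiple of
\begin{equation}\label{e.old}
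\ep^{\beta(2+d-s)}+\X\ep^s,
\end{equation}
where $\X$ has an exponential moment and $\beta>0$ is a small unspecified exponent. Lau~\cite{Lau} has extended their approach to coefficients of high contrast. For elliptic equations, the step from a small exponent to the optimal one was made under a finite range of dependence in~\cite{AKM1,GO}; see also~\cite{AKM2,AK1}.

The closest parabolic result is due to Geng and Xu~\cite{GX}, who assume a space-time spectral gap inequality instead of a finite range of dependence. For $C^1$ domains, $f=0$ and each given $F\in L^2$, they bound every finite moment of $\|u^\ep-u\|_{L^2}$ by $\ep|\log\ep|$ if $d\ge3$ and by $\ep|\log\ep|^{7/4}$ if $d=2$. For periodic coefficients, the rate is $\ep$ in $C^{1,1}$ cylinders~\cite{GS}, while in Lipschitz cylinders Xu and Zhou~\cite{XZ} obtained $\ep|\log\ep|$. A similar logarithm appears in the elliptic estimate of~\cite{KLS}. These last four papers treat systems, whereas we consider scalar equations.

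We obtain the optimal form of~\eqref{e.old} under the hypotheses of~\cite{ABM}. The rate is $\ep^{1-1/p}$ for every $p\in[2,\infty]$, and the stochastic integrability reaches the endpoint $s=2+d$. There is no logarithmic loss from the dimension or from the boundary. To our knowledge, the rate $\ep$ for arbitrary $F\in L^2$ in Lipschitz cylinders is new even for periodic coefficients.

The object we study is the commutator $(\a-\ab)\nabla w$ of an arbitrary local solution $w$. Its importance was recognized in~\cite{AKM1,DGO}, and higher-order versions were introduced in~\cite{DO}. Weak bounds on it that are uniform in $w$ are used in place of correctors in~\cite{AK2,Lau}. We show that, after subtracting one deterministic term of higher order, its averages at scale $r$ decay \emph{faster} than $r^{-1}$. As in~\cite{AKM1,GO}, the gain comes from comparison with a sum of local random variables. This extra decay makes the errors summable over all length scales. Near the boundary we use duality, as in~\cite{KLS,Su,GS}, and a large-scale Rellich estimate of the kind proved in~\cite{Sh1}. The last logarithm is removed with a bilinear estimate of Dahlberg~\cite{D2}.

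\subsection{Assumptions}
Let $d\ge2$ and $\Lambda\ge1$. The field $\a:\R\times\R^d\to\R^{d\times d}$ is measurable, not necessarily symmetric, and satisfies $\xi\cdot\a\xi\ge\Lambda^{-1}|\xi|^2$ and $|\a\xi|\le\Lambda|\xi|$. For a Borel set $W$, let $\mathcal F_W$ be generated by the integrals $\int_W\varphi\a$ with $\varphi\in C_c^\infty(\R^{1+d})$. The law $\P$ of $\a$ satisfies the following two conditions.
\begin{enumerate}
\item[(P1)] It is invariant under translations by $\Z\times\Z^d$.
\item[(P2)] If $\dist(W,W')\ge1$, then $\mathcal F_W$ and $\mathcal F_{W'}$ are independent.
\end{enumerate}

\subsection{Notation}
We put $D:=2+d$, $K:=D+1$, $\lambda:=16d$ and $\N:=\{0,1,\dots\}$. Parabolic cubes and lattices are
\[
\cu_r(z):=z+(-r^2,r^2)\times(-r,r)^d,\qquad \cu_r:=\cu_r(0),\qquad \ZZ_r:=r^2\Z\times r\Z^d.
\]
We fix $\eta\in C^\infty_c(\cu_1)$ whose integer translates sum to one. By parabolic rescaling it gives a partition of unity $(\eta_{z,r})_{z\in\ZZ_r}$ with $\eta_{z,r}\in C_c^\infty(\cu_r(z))$. Smoothness at scale $r$ is measured by the function
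\[
|\Phi|_{r,k}:=\sum_{i+j\le k}r^{2i+j}|\partial_t^i\nabla^j\Phi|.
\]

The norm of $\uL^q(W)$ is the $L^q$ norm for normalized Lebesgue measure. The space $W^{1,p}_\pa(V)$ consists of those $f\in L^p(I;W^{1,p}(U))$ with $\partial_tf\in L^p(I;W^{-1,p}(U))$. We write $H^1_\pa:=W^{1,2}_\pa$ and denote its dual by $\widehat H^{-1}_\pa$. With $H^{2,1}(V):=L^2(I;H^2(U))\cap H^1(I;L^2(U))$, we set
\[
[f]_p:=\|f\|_{W^{1,p}_\pa(V)}\quad(2\le p<\infty),\qquad
[f]_\infty:=\min\big\{\|f\|_{W^{1,\infty}(V)},\|f\|_{H^{2,1}(V)}\big\}.
\]
The set of $w\in H^1_\pa(W)$ solving $\partial_tw=\nabla\cdot(\a\nabla w)$ is $\A(W)$. We write $\LL:=\nabla\cdot\ab\nabla$ and call $h$ \emph{caloric} if $\partial_th=\LL h$.

As in~\cite{ABM}, $X\le\O_s(\theta)$ means $\E[\exp((X_+/\theta)^s)]\le2$. The least $\theta$ with $|X|\le\O_2(\theta)$ is the norm $\|X\|_{\psi_2}$. For independent centered variables, $\|\sum X_i\|_{\psi_2}^2\le C\sum\|X_i\|_{\psi_2}^2$.

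\subsection{Statement of the main results}
Let $\Err_p(\ep)$ be the supremum of
\begin{equation}\label{e.error}
\|u^\ep-u\|_{L^2(V)}+\|\nabla u^\ep-\nabla u\|_{\widehat H^{-1}_\pa(V)}+\|\a^\ep\nabla u^\ep-\ab\nabla u\|_{\widehat H^{-1}_\pa(V)}
\end{equation}
over all data in~\eqref{e.pde} with $[f]_p+\|F\|_{L^2(V)}\le1$.

\begin{theorem}\label{t.main}
Fix $p\in[2,\infty]$, a Lipschitz domain $U\subseteq B_1$ and an open interval $I\subseteq(-1,1)$. There exist $\gamma>0$ and $C<\infty$, depending only on $(p,V,d,\Lambda)$, and a random variable $\X\ge1$ with
\[
\X\le\O_{2+d}(C)
\]
such that, for every $\ep\in(0,1]$,
\begin{equation}\label{e.main}
\Err_p(\ep)\le C\big(\ep+(\ep\X)^{1+\gamma}\big)^{1-\frac1p}.
\end{equation}
\end{theorem}

Thus $\Err_p(\ep)\le C\ep^{1-1/p}$, with a deterministic constant, as soon as $\ep\le\X^{-1-1/\gamma}$. Since $\Err_p\le C$ by the energy estimate, we also have for all $\ep$
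\begin{equation}\label{e.simple}
\Err_p(\ep)\le C(\ep\X)^{1-\frac1p}.
\end{equation}
Distinguishing whether or not $\X^D\ep^s\le1$, we recover~\eqref{e.old} with $\beta=(1-1/p)/D$, with $\X^D$ as the random variable, and with constants independent of $s$.

The second result shows that the exponents are the right ones.

\begin{theorem}[Optimality]\label{t.opt}
Let $U=(0,1/d)^d$, $I=(-1/4,0)$ and $p\in[2,\infty]$.
\begin{enumerate}
\item[(i)] For some law satisfying our assumptions, $\liminf_{\ep\to0}\ep^{\frac1p-1}\Err_p(\ep)>0$ almost surely.
\item[(ii)] Put $\nu:=1+D/2-D/p$ if $p<\infty$, and $\nu:=2$ if $p=\infty$. For a random checkerboard, there exist $c,C\in(0,\infty)$ such that, whenever $0<\ep\le\rho\le c$,
\[
\P\big[\Err_p(\ep)\ge c\rho^\nu\big]\ge\exp\big(-C(\rho/\ep)^{2+d}\big).
\]
\end{enumerate}
\end{theorem}

With $\rho$ fixed, (ii) shows that $\O_{2+d}$ cannot be replaced by $\O_s$ for any $s>2+d$. One might hope for a random part of central limit size, namely $\Err_p(\ep)\le C\ep^{1-1/p}+\O_2(C\ep^{D/2})$. Sending $\ep\to0$ and then $\rho\to0$ in (ii) shows that this is false when $\nu<D/2$, in particular when $p<2+d$. We do not identify the best $\gamma$ in~\eqref{e.main}, which governs deviations of intermediate size.

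\subsection{Outline of the paper}
Section~\ref{s.basic} lists the results taken from~\cite{ABM} and defines the quantity to be iterated. Section~\ref{s.iter} contains the renormalization argument. Theorem~\ref{t.main} is deduced in Section~\ref{s.CDP} by deterministic arguments, and Theorem~\ref{t.opt} is proved in Section~\ref{s.opt}. Appendix~\ref{s.app} contains the boundary layer estimates for constant coefficients.

\section{The commutator and its basic properties}\label{s.basic}

\subsection{Homogenization with a small exponent}
We use the following results of~\cite{ABM}, in which $s\in(0,D)$ is arbitrary.
\begin{enumerate}
\item[(A1)] (Theorem 1.1.) The matrix $\ab$ is elliptic, with constants depending on $(d,\Lambda)$. If $V=(t_-,0)\times U\subseteq(-\frac14,0)\times B_1$, $F=0$ and $f$ is a fixed polynomial, then~\eqref{e.error} is at most $C\ep^{\beta(D-s)}+\O_1(C\ep^s)$ for some $\beta>0$.
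\item[(A2)] (Proposition 6.1.) Let $Q_R:=(-R^2,0]\times B_R$. There exist $\alpha>0$ and $\X_s\le\O_s(C)$ such that, for $R\ge\X_s$ and $w\in\A(Q_R)$, some caloric $h$ in $Q_{R/2}$ satisfies
\[
\|w-h\|_{\uL^2(Q_{R/2})}\le CR^{-\alpha(D-s)}\inf_{k\in\R}\|w-k\|_{\uL^2(Q_R)}.
\]
\item[(A3)] (Proposition B.2, the Meyers estimate.) For every $q\ge2$ close enough to $2$, depending on $(V,d,\Lambda)$, the solution of $\partial_tv-\nabla\cdot(\a\nabla v)=\nabla\cdot G$ in $V$ with zero data satisfies $\|\nabla v\|_{L^q(V)}\le C\|G\|_{L^q(V)}$.
\end{enumerate}
We also use the Poincar\'e and Caccioppoli inequalities~\cite[Corollary 3.4 and Lemma B.3]{ABM}: for $w\in\A(\cu_{2r})$,
\[
c\|\nabla w\|_{\uL^2(\cu_r)}\le r^{-1}\inf_{k\in\R}\|w-k\|_{\uL^2(\cu_{2r})}\le C\|\nabla w\|_{\uL^2(\cu_{2r})}.
\]

Let $\mathcal P$ be the space of caloric polynomials of degree at most two, counting $t$ with degree two. For $P\in\mathcal P$, let $T_{z,r}P\in\A(\cu_{2\lambda r}(z))$ agree with $P$ on the parabolic boundary. The map $T_{z,r}$ is linear and fixes constants, and $\|\nabla T_{z,r}P\|_{L^2}\le C\|\nabla P\|_{L^2}$ on this cube.

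\begin{lemma}\label{l.input}
Let $\tau>0$ and $s\in(0,D)$. There exist $c,C$ such that, for each integer $r\ge1$, the following hold with probability at least $1-C\exp(-cr^s)$.
\begin{enumerate}
\item[(i)] For every $w\in\A(\cu_{\lambda r})$ there is a caloric $h$ in $\cu_{4r}$ with $\|w-h\|_{\uL^2(\cu_{4r})}\le\tau r\|\nabla w\|_{\uL^2(\cu_{\lambda r})}$.
\item[(ii)] For every $P\in\mathcal P$, $\|T_{0,r}P-P\|_{\uL^2(\cu_{2\lambda r})}\le\tau r\|\nabla P\|_{\uL^2(\cu_{2\lambda r})}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r$ is large. For (i), apply (A2) in $(16r^2,0)+Q_{\lambda r}$ and then the Poincar\'e inequality. For (ii), translate the cube so that it ends at time zero, rescale with $\ep=(\lambda^2r)^{-1}$, and apply (A1) to a basis of $\mathcal P$.
\end{proof}

The field $\a^*(t,x):=\a(-t,x)^T$ satisfies the same assumptions as $\a$, and its homogenized matrix $\ab^*$ is $\ab^T$. To check this, let $w\in\A(\cu_{2\lambda r})$ have data $\xi\cdot x$, and let $w^*$ solve $-\partial_tw^*=\nabla\cdot(\a^T\nabla w^*)$ with lateral and final data $\xi'\cdot x$. Then $\partial_t(ww^*)=\nabla\cdot(w^*\a\nabla w-w\a^T\nabla w^*)$. After rescaling, (A1) gives strong $L^2$ convergence of the solutions and weak convergence of the fluxes as $r\to\infty$. The limiting identity is $\xi'\cdot\ab\xi=\xi\cdot\ab^*\xi'$.

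\subsection{Definition of the commutator}
For a matrix $A$ and a three-tensor $B$, define, with summation over repeated indices,
\[
\CC_{A,B}(\Phi,w):=\int\Big(\Phi\cdot(\a-A)\nabla w-B_{ijk}\,\partial_k\Phi_i\,\partial_jw\Big).
\]
For an integer $r\ge1$ and $z\in\Z^{1+d}$, let
\[
\EE_{A,B}(z,r):=\sup r^{-D}|\CC_{A,B}(\Phi,w)|,
\]
the supremum being over $\Phi\in C_c^\infty(\cu_r(z);\R^d)$ with $|\Phi|_{r,K}\le1$ and $w\in\A(\cu_{\lambda r}(z))$ with $\|\nabla w\|_{\uL^2(\cu_{\lambda r}(z))}\le1$.

The law of $\EE_{A,B}(z,r)$ does not depend on $z$. It is $\mathcal F_{\cu_{\lambda r}(z)}$-measurable, because countably many test fields and boundary data suffice in the supremum. By (P2), we can split $\ZZ_r$ into $C(d)$ classes within each of which the $\sigma$-algebras $\mathcal F_{\cu_{2\lambda r}(z)}$ are independent. We call these the \emph{independence classes}.

\begin{lemma}\label{l.basic}
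We have
\begin{equation}\label{e.det}
\begin{gathered}
\EE_{A,B}(z,r)\le C(1+|A|+r^{-1}|B|),\\
|\EE_{A,B}(z,r)-\EE_{A',B'}(z,r)|\le C(|A-A'|+r^{-1}|B-B'|).
\end{gathered}
\end{equation}
For integers $1\le r\le R/2$,
\begin{equation}\label{e.subadd}
\EE_{A,B}(0,R)^2\le C(r/R)^D\sum_{z\in\ZZ_r\cap\cu_{2R}}\EE_{A,B}(z,r)^2.
\end{equation}
\end{lemma}

\begin{proof}
The bounds~\eqref{e.det} follow from the Cauchy-Schwarz inequality. For~\eqref{e.subadd}, write $\Phi=\sum_z\eta_{z,r}\Phi$. If $\eta_{z,r}\Phi\ne0$, then $z\in\cu_{2R}$, $\cu_{\lambda r}(z)\subseteq\cu_{\lambda R}$ and
\[
|\CC_{A,B}(\eta_{z,r}\Phi,w)|\le Cr^{D/2}\EE_{A,B}(z,r)\|\nabla w\|_{L^2(\cu_{\lambda r}(z))}.
\]
These cubes have bounded overlap, so the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

\section{Convergence of the commutator}\label{s.iter}

The main result of this section is the following estimate. What matters later is that $\kappa$ exceeds one.

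\begin{theorem}\label{t.comm}
For every $\kappa\in(1,2)$, there exist $C(\kappa,d,\Lambda)<\infty$ and a deterministic tensor $\bb$ with $|\bb|\le C$ such that, for every integer $r\ge1$,
\[
\EE_{\ab,\bb}(0,r)\le\O_{D/\kappa}(Cr^{-\kappa}).
\]
\end{theorem}

\subsection{One step of the renormalization}

\begin{lemma}\label{l.step}
There exists $C_0(d,\Lambda)$ and, for $\kappa\in(1,2)$ and each integer $L\ge2\lambda$, a constant $C_L(\kappa,d,\Lambda)$ with the following property. Given $(A,B)$ and an integer $r\ge1$, put $e:=\|\EE_{A,B}(0,r)\|_{\psi_2}$ and $R:=Lr$. There is a deterministic pair $(A',B')$ such that $|A'-A|+r^{-1}|B'-B|\le C_0e$ and
\[
\|\EE_{A',B'}(0,R)\|_{\psi_2}\le C_0L^{-2}e+C_Lr^{-\kappa}(1+|A'|+R^{-1}|B'|).
\]
\end{lemma}

\begin{proof}
In this proof, constants denoted by $C$ do not depend on $L$. Write $\ZZ:=\ZZ_r\cap\cu_{2R}$, $\CC:=\CC_{A,B}$ and $\EE_z:=\EE_{A,B}(z,r)$, and drop the index $r$ from $\eta_{z,r}$ and $T_{z,r}$. Let $G$ be the event that Lemma~\ref{l.input}(i) holds at scale $R$ and that Lemma~\ref{l.input}(ii) holds at scale $r$ around each $z\in\ZZ$, both with $\tau=L^{-3-D}$. Since $2\kappa<4\le D$, we may take $s=2\kappa$, which gives
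\begin{equation}\label{e.bad}
\|\mathbf 1_{G^c}\|_{\psi_2}\le C_Lr^{-\kappa}.
\end{equation}
We work on $G$ and fix $(\Phi,w)$ admissible in the definition of $\EE(0,R)$.

\smallskip
\emph{Step 1.} We replace $w$ by local solutions. Let $h$ be its caloric approximation. The Poincar\'e inequality and interior estimates give $|\nabla h|_{R,K+1}\le C$ in $\cu_{3R}$. For $z\in\ZZ$, the parabolic Taylor polynomial $P_z$ of degree two of $h$ at $z$ belongs to $\mathcal P$, and $|h-P_z|\le CrL^{-2}$ in $\cu_{2\lambda r}(z)\subseteq\cu_{3R}$. Hence
\[
\|w-T_zP_z\|_{\uL^2(\cu_{2\lambda r}(z))}\le CL^{D/2}\tau R+CrL^{-2}+C\tau r\le CrL^{-2}.
\]
The difference $w-T_zP_z$ is itself a solution. By the Caccioppoli inequality and the definition of $\EE_z$,
\[
r^{-D}|\CC(\eta_z\Phi,w-T_zP_z)|\le CL^{-2}\EE_z.
\]
In coordinates $(t,x)$ centered at $z$, we also have $|\eta_z(\Phi-\Phi(z)-x_k\partial_k\Phi(z))|_{r,K}\le CL^{-2}$. In these coordinates put $P_{jk}:=\frac12x_jx_k+\frac12(\ab_{jk}+\ab_{kj})t\in\mathcal P$, so that $P_z=h(z)+x_j\partial_jh(z)+P_{jk}\,\partial_j\partial_kh(z)$. With $(\mathbf e_i)$ the standard basis of $\R^d$, define $\Theta_z=(\Theta^1,\Theta^2,\Theta^3)$ by
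\begin{gather*}
\Theta^1_{ij}:=r^{-D}\CC(\eta_z\mathbf e_i,T_zx_j),\qquad
\Theta^2_{ijk}:=r^{-D-1}\CC(\eta_zx_k\mathbf e_i,T_zx_j),\\
\Theta^3_{ijk}:=r^{-D-1}\CC(\eta_z\mathbf e_i,T_zP_{jk}).
\end{gather*}
These random variables do not depend on $(\Phi,w)$. They are identically distributed and $\mathcal F_{\cu_{2\lambda r}(z)}$-measurable, and $|\Theta_z|\le C\EE_z$. Set
\[
S:=\big(\Phi_i\,\partial_jh,\ \ r\,\partial_k\Phi_i\,\partial_jh,\ \ r\,\Phi_i\,\partial_j\partial_kh\big).
\]
This function is compactly supported in $\cu_R$ and satisfies $|S|_{R,D}\le C$. In $r^{-D}\CC(\eta_z\Phi,T_zP_z)$, the pairing of the linear part of $\Phi$ with the quadratic part of $P_z$ is at most $CL^{-2}\EE_z$. Summing over $z$, we therefore get
\begin{equation}\label{e.local}
\Big|R^{-D}\CC(\Phi,w)-L^{-D}\sum_{z\in\ZZ}S(z)\cdot\Theta_z\Big|\le CL^{-2-D}\sum_{z\in\ZZ}\EE_z.
\end{equation}

\emph{Step 2.} We bound the fluctuations, uniformly in $S$. Expand $S$ in the Fourier modes $(\omega_n)_{n\in\Z^{1+d}}$ of the box $\cu_{2R}$, normalized by $|\omega_n|=1$. The coefficients are at most $C(1+|n|)^{-D}$, which is summable. Thus
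\[
\Big|L^{-D}\sum_{z\in\ZZ}S(z)\cdot(\Theta_z-\E\Theta_0)\Big|\le Y:=C\sum_n(1+|n|)^{-D}\Big|L^{-D}\sum_{z\in\ZZ}\omega_n(z)(\Theta_z-\E\Theta_0)\Big|.
\]
The variable $Y$ is defined on the whole probability space. Splitting $\ZZ$ into independence classes gives $\|Y\|_{\psi_2}\le CL^{-D/2}e\le CL^{-2}e$.

\smallskip
\emph{Step 3.} We absorb the mean into the constants. Put
\[
A':=A+\E\Theta^1,\qquad B':=B+r(\E\Theta^2-\E\Theta^3).
\]
Since $|\E\Theta_0|\le Ce$, the pair $(A',B')$ is as close to $(A,B)$ as claimed. The midpoint rule gives $|L^{-D}\sum_zS(z)-R^{-D}\int S|\le CL^{-2}$. Integrating by parts in the third component,
\[
\int S\cdot\E\Theta_0=\int\Big(\Phi\cdot(A'-A)\nabla h+(B'-B)_{ijk}\,\partial_k\Phi_i\,\partial_jh\Big).
\]
Replacing $h$ by $w$ on the right costs at most $C\tau eR^D$, by another integration by parts. The resulting expression is $\CC(\Phi,w)-\CC_{A',B'}(\Phi,w)$. Together with~\eqref{e.local} and Step 2, this shows that
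\[
\EE_{A',B'}(0,R)\mathbf 1_G\le Y+CL^{-2}e+CL^{-2-D}\sum_{z\in\ZZ}\EE_z.
\]
The $\psi_2$ norm of the right side is at most $CL^{-2}e$. On $G^c$ we use~\eqref{e.det} and~\eqref{e.bad}.
\end{proof}

\subsection{Iteration over the scales}

\begin{proof}[Proof of Theorem~\ref{t.comm}]
\emph{Step 1.} We prove a subgaussian bound along a sequence of scales. Fix $L$ with $C_0L^{-2}\le\frac12L^{-\kappa}$ and put $r_n:=L^n$. Starting from $(A_0,B_0):=(\ab,0)$, Lemma~\ref{l.step} produces pairs $(A_n,B_n)$. Let $e_n:=\|\EE_{A_n,B_n}(0,r_n)\|_{\psi_2}$ and $s_n:=1+\sum_{j\le n}e_j$. Since $|A_{n+1}|+r_{n+1}^{-1}|B_{n+1}|\le Cs_n$, we have
\[
e_{n+1}\le\tfrac12L^{-\kappa}e_n+Cr_n^{-\kappa}s_n.
\]
Summation gives $s_{n+1}\le C+C\sum_{j\le n}r_j^{-\kappa}s_j$, so $(s_n)$ is bounded by Gronwall's lemma. The recursion then gives $e_n\le Cr_n^{-\kappa}$. As $\kappa>1$, the pairs converge to some $(A,\bb)$, and $|A_n-A|+r_n^{-1}|B_n-\bb|\le Cr_n^{-\kappa}$. By~\eqref{e.det},
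\begin{equation}\label{e.gauss}
\EE_{A,\bb}(0,r_n)\le\O_2(Cr_n^{-\kappa}).
\end{equation}
To identify $A$, take $w=T_{0,r}(\xi\cdot x)$ and $\Phi(t,x)=\Phi_0(t/r^2,x/r)$ with $\Phi_0\in C_c^\infty(\cu_1;\R^d)$. By (A1), $r^{-D}\CC_{A,\bb}(\Phi,w)$ tends to $\int\Phi_0\cdot(\ab-A)\xi$ in probability. Hence $A=\ab$.

\smallskip
\emph{Step 2.} We improve the integrability. Write $\EE:=\EE_{\ab,\bb}$ and let $r=r_n\le R/2$. By~\eqref{e.gauss} and H\"older's inequality over the independence classes,
\[
\E\exp\Big(cr^{2\kappa}\sum_{z\in\ZZ_r\cap\cu_{2R}}\EE(z,r)^2\Big)\le\exp\big(C(R/r)^D\big).
\]
Chebyshev's inequality and~\eqref{e.subadd} give $\P[\EE(0,R)>C_1r^{-\kappa}]\le\exp(-(R/r)^D)$ for some constant $C_1$. We claim that, for all $t>0$,
\[
\P[\EE(0,R)>t]\le2\exp(-cR^Dt^{D/\kappa}).
\]
By~\eqref{e.det} we may assume $t\le C$. The least $n$ with $C_1r_n^{-\kappa}\le t$ then satisfies $r_n\le Ct^{-1/\kappa}$. If $r_n\le R/2$, the claim follows from the previous bound. Otherwise $R^Dt^{D/\kappa}\le C$, and it holds for small $c$. Integrating the tail proves the theorem.
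\end{proof}

\subsection{The random length scale}
From now on $\kappa=7/4$ and $V$ is as in Theorem~\ref{t.main}. Define
\[
\delta(t,x):=\min\{\dist(x,\partial U),\dist(t,\partial I)^{1/2}\}\ \text{ in }V,\qquad V_\rho:=V\cap\{\delta<\rho\},
\]
and set $\delta:=0$ outside $V$. Note that $|V_\rho|\le C\rho$. Put $M:=8\lambda d$.

Let $\widetilde\EE(z,r)$ be the sum of $\EE_{\ab,\bb}(z,r)$ and the same quantity for $\a^*$, with its own tensor $\bb^*$, at the time reflection of $z$. It controls the commutators of both the equation and its adjoint. It obeys the bound of Theorem~\ref{t.comm} and is $\mathcal F_{\cu_{\lambda r}(z)}$-measurable. If $\rho/\ep$ is an integer and $z=(t,x)\in\ZZ_\rho$, we write $\EE^\ep(z,\rho):=\widetilde\EE((t/\ep^2,x/\ep),\rho/\ep)$.

\begin{proposition}\label{p.scale}
Let $m\ge2D$. There exist $\gamma>0$, $C<\infty$ and $1\le\X\le\O_D(C)$ with the following property. Whenever $\ep\X\le1$, there is $\ell\in\ep2^\N$ with $\ell\le C(\ep+(\ep\X)^{1+\gamma})$ such that, for all $\rho\in\ell2^\N$ with $\rho\le1$,
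\begin{equation}\label{e.scale}
\Big(\rho^D\sum_{z\in\ZZ_\rho\cap V}\EE^\ep(z,\rho)^m\Big)^{\frac1m}
+\Big(\rho^{D-1}\sum_{z\in\ZZ_\rho\cap V_{5M\rho}}\EE^\ep(z,\rho)^m\Big)^{\frac1m}\le C\Big(\frac\ell\rho\Big)^{\frac32}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $k\ge1$, and consider at most $n$ independent variables $Y_i\ge0$ with $\E e^{Y_i}\le2$. We claim that
\begin{equation}\label{e.conc}
\P\Big[\sum_iY_i^k>y^k\Big]\le C_ke^{-y/4}\qquad\text{for }y\ge C_kn^{1/k}.
\end{equation}
First, $\P[\max Y_i>y]\le2y^ke^{-y}$. Next, $Z_i:=\frac12y^{1-k}Y_i^k\mathbf 1_{\{Y_i\le y\}}$ is at most $Y_i/2$, so $\E e^{Z_i}\le1+\E[Z_ie^{Y_i/2}]\le1+Cy^{1-k}$. Thus $\P[\sum Z_i>y/2]\le\exp(-y/2+Cny^{1-k})$, and~\eqref{e.conc} follows.

\smallskip
\emph{Step 2.} For integers $r\le N$, let $J_0:=\ZZ_r\cap\cu_N$. Let $J_1$ consist of those $(t,x)\in J_0$ with
\[
\dist(x,N\partial U)\le6Mr\qquad\text{or}\qquad\dist(t,N^2\partial I)\le27M^2rN.
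\]
Then $|J_i|\le C(N/r)^{D-i}$. Define
\[
G(N,r):=\max_{i=0,1}\Big((r/N)^{D-i}\sum_{z\in J_i}\widetilde\EE(z,r)^m\Big)^{1/m}.
\]
We apply~\eqref{e.conc} in each independence class, with $Y_z=cr^D\widetilde\EE(z,r)^{D/\kappa}$ and $k=\kappa m/D$. This gives $C_*\ge1$ such that, for $t\ge C_*$,
\[
\P[G(N,r)>(t/r)^\kappa]\le C\exp\big(-ct^D(N/r)^{1/k}\big).
\]
Let $E(N,t)$ be the event that $G(N,r)>(t/r)^{3/2}$ for some $r\in2^\N\cap[t,N]$. For such $r$, use the last display with $t(r/t)^{1/7}$ in place of $t$. Since $D/7\ge1/k$, and there are at most $1+\log_2(N/t)$ values of $r$, we obtain
\begin{equation}\label{e.ENt}
\P[E(N,t)]\le C\exp\big(-ct^D(N/t)^{1/k}\big).
\end{equation}

\emph{Step 3.} Put $\gamma:=1/(2kD)$ and $t(N,x):=C_*+x(x/N)^\gamma$. Let $\X$ be the least integer $x\ge1$ such that none of the events $E(N,t(N,x))$ with $N\ge x$ occurs. By~\eqref{e.ENt}, for every integer $x\ge1$,
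\[
\P[\X>x]\le C\sum_{N\ge x}\exp\big(-cx^D(N/x)^{1/(2k)}\big)\le C\exp(-cx^D).
\]
If $\ep\X\le1$, take $N:=\lceil1/\ep\rceil$, and let $\ell/\ep$ be the least power of two not smaller than $t(N,\X)$. For $\rho=\ep r$, the two index sets in~\eqref{e.scale} rescale into $J_0$ and $J_1$, because $|N-\ep^{-1}|\le1$ and $|N^2-\ep^{-2}|\le2N$. As $\rho\le2r/N$, this proves~\eqref{e.scale}.
\end{proof}

\section{Optimal homogenization of the Cauchy-Dirichlet problem}\label{s.CDP}

This section is deterministic. Given $p$, we fix $q>2$ so close to $2$ that (A3) and the results of Appendix~\ref{s.app} apply (for both $p$ and $\infty$), and that
\[
\frac1m:=\frac12-\frac1q\le\frac1{2D}.
\]
We take $\X$ and $\ell$ from Proposition~\ref{p.scale}. Since $\Err_p\le C$, we may assume that $\ep\X\le1$ and $\ell\le1$. It then suffices to prove $\Err_p(\ep)\le C\ell^{1-1/p}$. A \emph{scale} will mean an element of $\ell2^\N\cap(0,1]$, and sums over $\rho$ run over scales.

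Choose smooth cutoffs $\chi_\rho(t,x)=\chi_\rho'(t)\chi''_\rho(x)$, with factors taking values in $[0,1]$, such that $\chi_\rho=0$ on $\{\delta\le M\rho\}$, $\chi_\rho=1$ on $\{\delta\ge2M\rho\}$ and $|\chi_\rho|_{\rho,k}\le C_k$. Then $\zeta_\rho:=\chi_\rho-\chi_{2\rho}$ is supported in $\{M\rho\le\delta\le4M\rho\}$, and $\chi_\sigma=\sum_{\rho\ge\sigma}\zeta_\rho$. By the choice of $M$, the values of $\delta$ at a point of $\cu_\rho(z)$ and at a point of $\cu_{\lambda\rho}(z)$ differ by less than $M\rho/2$.

We write $\|\Phi\|_{\rho,s}$ for the $L^s(\R^{1+d})$ norm of $|\Phi|_{\rho,2K}$, and set
\[
\KK(\Phi,w):=\int_V\Phi\cdot(\a^\ep-\ab)\nabla w,\qquad
\BB(\Phi,w):=\int_V\bb_{ijk}\,\partial_k\Phi_i\,\partial_jw,\qquad \CC^\ep:=\KK-\ep\BB.
\]
Thus $\CC^\ep$ is the rescaling of $\CC_{\ab,\bb}$. The next two lemmas also hold for the adjoint equation, with the same proofs.

\subsection{Test fields with a single scale}

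\begin{lemma}\label{l.single}
Let $\rho$ be a scale and let $\Phi$ be smooth and supported in $\{\delta\ge M\rho\}$. Let $w\in H^1_\pa(V)$ solve $\partial_tw-\nabla\cdot(\a^\ep\nabla w)=F$ in $\{\delta>\rho\}$, with $\|F\|_{L^2(V)}\le1$. Then
\[
|\CC^\ep(\Phi,w)|\le C(\ell/\rho)^{3/2}\,\Pi+C\ell\|\Phi\|_{\rho,q},
\]
where $\Pi$ is either of
\[
\Pi_1:=\|\Phi\|_{\rho,2}\|\nabla w\|_{L^q(V)},\qquad\Pi_2:=\|\Phi\|_{\rho,q}\|\nabla w\|_{L^2(V)}.
\]
If $\Phi$ is supported in $\{\delta\le4M\rho\}$, we may also take $\Pi=\Pi_3:=\rho^{1/m}\|\Phi\|_{\rho,q}\|\nabla w\|_{L^2(V_{5M\rho})}$.
\end{lemma}

\begin{proof}
Suppose first that $F=0$. If $\eta_{z,\rho}\Phi\ne0$, then $\cu_{\lambda\rho}(z)\subseteq\{\delta>\rho\}$, and the Sobolev embedding gives
\begin{equation}\label{e.cube}
|\CC^\ep(\eta_{z,\rho}\Phi,w)|\le C\EE^\ep(z,\rho)\,\big\||\Phi|_{\rho,2K}\big\|_{L^2(\cu_\rho(z))}\|\nabla w\|_{L^2(\cu_{\lambda\rho}(z))}.
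\end{equation}
Bound one of the two $L^2$ norms by $C\rho^{D/m}$ times the $L^q$ norm. Then sum over $z$, using H\"older's inequality with exponents $(m,q,2)$ and~\eqref{e.scale}. In the case of $\Pi_3$, all the cubes lie in $V_{5M\rho}$.

For general $F$, let $\sigma\le\rho$ be a scale and let $z\in\ZZ_\sigma$ satisfy $\eta_{z,\sigma}\Phi\neq0$. Let $w_{z,\sigma}$ solve the equation with source $F$ and zero data in $\cu_{\lambda\sigma}(z)$. On this cube, $\|\nabla w_{z,\sigma}\|_{L^2}\le C\sigma\|F\|_{L^2}$. Put $S_\sigma:=\sum_z\CC^\ep(\eta_{z,\sigma}\Phi,w_{z,\sigma})$. The Cauchy-Schwarz inequality gives $|S_\ell|\le C\ell\|\Phi\|_{\rho,q}$. Moreover, for $\sigma<\rho$,
\begin{align*}
\CC^\ep(\Phi,w)-S_\rho&=\sum_z\CC^\ep(\eta_{z,\rho}\Phi,w-w_{z,\rho}),\\
S_{2\sigma}-S_\sigma&=\sum_{y,z}\CC^\ep(\eta_{y,2\sigma}\eta_{z,\sigma}\Phi,w_{y,2\sigma}-w_{z,\sigma}).
\end{align*}
In the last sum, each $z$ has boundedly many relevant $y$, and $\cu_{\lambda\sigma}(z)\subseteq\cu_{2\lambda\sigma}(y)$ for these. All the differences on the right solve the homogeneous equation, so~\eqref{e.cube} applies to them. Arguing as for $\Pi_2$, we find that the source contributes at most $C\sum_{\sigma\ge\ell}(\ell/\sigma)^{3/2}\sigma\|\Phi\|_{\rho,q}\le C\ell\|\Phi\|_{\rho,q}$.
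\end{proof}

\subsection{Summation over the scales}

\begin{lemma}\label{l.sum}
Let $\alpha,\beta\in[0,\frac12]$ and let $\sigma$ be a scale. Let $\Psi=\Psi^0+\Psi^1$, where $\|\Psi^0\|_{H^1_\pa(V)}\le1$ and $\Psi^1$ is caloric in $V$, forward or backward in time, with
\[
\rho^{1/m}\|\Psi^1\|_{L^q(V_\rho)}\le\rho^\alpha\quad\text{for all }\rho>0.
\]
Let $w\in H^1_\pa(V)$ solve $\partial_tw-\nabla\cdot(\a^\ep\nabla w)=F$ in $\{\delta>\sigma\}$, with $\|F\|_{L^2(V)}\le1$ and
\[
\|\nabla w\|_{L^2(V_\rho)}\le\rho^\beta\quad\text{for all }\rho\ge\sigma.
\]
If $\beta>0$, assume also that $\|\nabla w\|_{L^q(V)}\le1$. Then
\begin{equation}\label{e.sum}
|\KK(\Psi,w)-\ep\BB(\chi_\sigma\Psi^1,w)|\le C\sigma^{\alpha+\beta}.
\end{equation}
If $\alpha+\beta<1$, then $|\KK(\Psi,w)|\le C\sigma^{\alpha+\beta}$, with $C$ depending also on $\alpha+\beta$.
\end{lemma}

\begin{proof}
Let $\Psi^0_\rho$ be the mollifications of $\Psi^0$ given by Lemma~\ref{l.moll}, and put
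\[
\Phi_\rho:=\zeta_\rho(\Psi^0_\rho+\Psi^1),\qquad\Phi'_\rho:=\chi_{2\rho}(\Psi^0_\rho-\Psi^0_{2\rho}).
\]
The sum $\sum_{\rho\ge\sigma}(\Phi_\rho+\Phi_\rho')$ telescopes to $\chi_\sigma(\Psi^0_\sigma+\Psi^1)$. The expression in~\eqref{e.sum} therefore equals
\[
\KK((1-\chi_\sigma)\Psi,w)+\KK(\chi_\sigma(\Psi^0-\Psi^0_\sigma),w)+\ep\BB(\chi_\sigma\Psi^0_\sigma,w)+\sum_{\rho\ge\sigma}\CC^\ep(\Phi_\rho+\Phi'_\rho,w).
\]
By Lemma~\ref{l.moll} and H\"older's inequality, the first three terms are bounded by $C\sigma^{\alpha+\beta}$, $C\sigma$ and $C\ep(1+\sigma^{\beta-1/2})$, respectively. Each of these is at most $C\sigma^{\alpha+\beta}$.

Lemma~\ref{l.moll} and interior estimates for $\Psi^1$ give
\[
\rho^{1/m}\|\Phi_\rho\|_{\rho,q}\le C\rho^\alpha,\qquad\|\Phi'_\rho\|_{\rho,2}\le C\rho,\qquad\|\Phi'_\rho\|_{\rho,q}\le C\rho^{1-D/m}\le C\rho^{1/2}.
\]
For the last bound we used the Sobolev embedding in cubes of size $\rho$. Apply Lemma~\ref{l.single} to $\Phi_\rho$ with $\Pi_3$. Apply it to $\Phi'_\rho$ with $\Pi_1$ if $\beta>0$, and with $\Pi_2$ if $\beta=0$. Using $\ell\le\sigma^{\alpha+\beta}\rho^{1-\alpha-\beta}$, we get
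\[
|\CC^\ep(\Phi_\rho+\Phi'_\rho,w)|\le C(\ell/\rho)^{3/2}\rho^{\alpha+\beta}+C\ell\rho^{\alpha-1/m}\le C\sigma^{\alpha+\beta}\big((\sigma/\rho)^{1/2}+\rho^{1/q}\big).
\]
Summing over $\rho$ proves~\eqref{e.sum}. The last assertion follows by summing $|\BB(\zeta_\rho\Psi^1,w)|\le C\rho^{\alpha+\beta-1}$ over $\rho\ge\sigma$.
\end{proof}

\subsection{The proof of Theorem~\ref{t.main}}

\begin{proof}
Fix data with $[f]_p+\|F\|_{L^2(V)}\le1$, and put $\theta:=\frac12-\frac1p$. The difference $u^\ep-u$ has zero data and satisfies both
\begin{align}
(\partial_t-\nabla\cdot\a^\ep\nabla)(u^\ep-u)&=\nabla\cdot\big((\a^\ep-\ab)\nabla u\big),\label{e.diff1}\\
(\partial_t-\LL)(u^\ep-u)&=\nabla\cdot\big((\a^\ep-\ab)\nabla u^\ep\big).\label{e.diff2}
\end{align}
Backward equations in $V$ are solved below with zero lateral and final data.

\smallskip
\emph{Step 1.} We show that
\begin{equation}\label{e.rellich}
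\|\nabla u^\ep\|_{L^2(V_\sigma)}\le C\sigma^\theta\ \text{ for all }\sigma\ge\ell,\qquad\|\nabla u^\ep\|_{L^q(V)}\le C\ \text{ if }p>2.
\end{equation}
For $p=2$ this is the energy estimate, so let $p>2$. Proposition~\ref{p.layer} gives $\rho^{1/m}\|\nabla u\|_{L^q(V_\rho)}\le C\rho^\theta$ for all $\rho$. The second bound then follows from~\eqref{e.diff1} and (A3).

For the first bound, we may assume that $\sigma$ is a scale. Let $H$ vanish outside $V_\sigma$, with $\|H\|_{L^2}\le1$, and solve $-\partial_tw-\nabla\cdot((\a^\ep)^T\nabla w)=-\nabla\cdot H$. Then $\|\nabla w\|_{L^2(V)}\le C$, and~\eqref{e.diff1} gives
\[
\int_VH\cdot\nabla(u^\ep-u)=-\int_V\nabla u\cdot(\a^\ep-\ab)^T\nabla w.
\]
Let $u_0$ solve $(\partial_t-\LL)u_0=F\mathbf 1_V$ in $I\times\R^d$ with zero initial data. Its $H^{2,1}$ norm is at most $C$, hence so is $\|\nabla u_0\|_{H^1_\pa(V)}$, and $u-u_0$ is caloric in $V$. In view of Lemma~\ref{l.moll}, the adjoint version of Lemma~\ref{l.sum} applies, up to constant factors, with $\Psi^0=\nabla u_0$, $\Psi^1=\nabla(u-u_0)$, $\alpha=\theta$ and $\beta=0$. It bounds the last display by $C\sigma^\theta$. Taking the supremum over $H$ proves~\eqref{e.rellich}.

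We may now use Lemma~\ref{l.sum} with $w=u^\ep$, $\sigma=\ell$, $\alpha=\frac12$ and $\beta=\theta$. The choice $\Psi^1=0$ gives, for every $p\in[2,\infty]$,
\begin{equation}\label{e.flux}
\|(\a^\ep-\ab)\nabla u^\ep\|_{\widehat H^{-1}_\pa(V)}\le C\ell^{1-1/p}.
\end{equation}

\emph{Step 2.} We turn to the estimate
\begin{equation}\label{e.L2}
\|u^\ep-u\|_{L^2(V)}\le C\ell^{1-1/p}.
\end{equation}
Let $\|g\|_{L^2(V)}\le1$ and solve $(-\partial_t-\LL)v=g$. By~\eqref{e.diff2},
\[
\int_Vg\,(u^\ep-u)=-\KK(\nabla v,u^\ep).
\]
As in Step 1, write $v=v_0+h$, with $\|v_0\|_{H^{2,1}}\le C$ and $h$ backward caloric in $V$. By Proposition~\ref{p.layer} with time reversed, and by Lemma~\ref{l.moll},
\begin{equation}\label{e.h}
\|\nabla h\|_{L^q(V_\rho)}\le C\rho^{1/q},\qquad\int_I\|h(t)\|_\sharp^2\,dt\le C,
\end{equation}
where $\|\cdot\|_\sharp$ is defined in~\eqref{e.sharp}. Lemma~\ref{l.sum} with $\Psi^0=\nabla v_0$ and $\Psi^1=\nabla h$ proves~\eqref{e.L2} for $p<\infty$. For $p=\infty$, it reduces~\eqref{e.L2} to
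\begin{equation}\label{e.end}
|\BB(\chi_\ell\nabla h,u)|+|\BB(\chi_\ell\nabla h,u^\ep-u)|\le C.
\end{equation}

\emph{Step 3.} We prove~\eqref{e.end} for $p=\infty$. Estimating each layer separately would lose a factor $|\log\ell|$. For the first term, we instead apply Lemma~\ref{l.ell}(iii) at each time. By~\eqref{e.h} and Proposition~\ref{p.layer},
\[
|\BB(\chi_\ell\nabla h,u)|\le C\int_I\|h(t)\|_\sharp\|u(t)\|_\sharp\,dt\le C.
\]

For the second term we use duality once more. Put $(H_\rho)_j:=\bb_{ijk}\partial_k(\zeta_\rho\partial_ih)$ and $H:=\sum_{\rho\ge\ell}H_\rho$, and solve $(-\partial_t-\LL)y=-\nabla\cdot H$. By~\eqref{e.diff2},
\[
\BB(\chi_\ell\nabla h,u^\ep-u)=\int_VH\cdot\nabla(u^\ep-u)=-\KK(\nabla y,u^\ep).
\]
Interior estimates and~\eqref{e.h} give $\||H_\rho|_{\rho,k}\|_{L^q}\le C_k\rho^{1/q-1}$ for every $k$. By (A3), $\|\nabla y\|_{L^q(V)}\le C\ell^{1/q-1}$. On $\{M\rho/2<\delta<5M\rho\}$, only those $H_\sigma$ with $\sigma$ comparable to $\rho$ are nonzero. Interior estimates for $y$ in this set therefore give
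\[
\|\zeta_\rho\nabla y\|_{\rho,q}\le C\|\nabla y\|_{L^q(V)}+C\rho^{1/q-1}\le C\ell^{1/q-1}.
\]
Now write $\KK=\CC^\ep+\ep\BB$. Estimate $\CC^\ep$ by Lemma~\ref{l.single} with $\Pi_3$, and $\BB$ by H\"older's inequality. By~\eqref{e.rellich} and the identity $\frac1m+\frac12=1-\frac1q$,
\[
|\KK(\zeta_\rho\nabla y,u^\ep)|\le C\,\frac\ell\rho\,\rho^{\frac1m+\frac12}\,\ell^{\frac1q-1}=C\Big(\frac\ell\rho\Big)^{\frac1q}.
\]
These bounds are summable over $\rho\ge\ell$. Finally, H\"older's inequality gives $|\KK((1-\chi_\ell)\nabla y,u^\ep)|\le C\ell^{1/m}\ell^{1/q-1}\ell^{1/2}=C$. This proves~\eqref{e.end}.

\smallskip
\emph{Step 4.} Since $u^\ep-u$ vanishes on the lateral boundary, integration by parts shows that $\|\nabla u^\ep-\nabla u\|_{\widehat H^{-1}_\pa(V)}\le C\|u^\ep-u\|_{L^2(V)}$. Also $\a^\ep\nabla u^\ep-\ab\nabla u=(\a^\ep-\ab)\nabla u^\ep+\ab\nabla(u^\ep-u)$. Hence~\eqref{e.flux} and~\eqref{e.L2} give $\Err_p(\ep)\le C\ell^{1-1/p}$, as required.
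\end{proof}

\section{Optimality of the estimates}\label{s.opt}

All the examples have $F=0$, and the lower bounds concern only the $L^2$ error.

\begin{proof}[Proof of Theorem~\ref{t.opt}]
\emph{Step 1.} We prove (i) for $p=\infty$. Take any law for which the derivatives of $\a$ of each order are bounded by a deterministic constant and $b:=\nabla\cdot(\a\mathbf e_1)$ is not almost surely zero. A mollified checkerboard will do. With $f=u=x_1$, we have $(\partial_t-\nabla\cdot\a^\ep\nabla)(u^\ep-u)=\ep^{-1}b^\ep$, where $b^\ep(t,x):=b(t/\ep^2,x/\ep)$. Test with $\varphi b^\ep$, for a fixed nonzero $0\le\varphi\in C_c^\infty(V)$, and move all derivatives onto the test function. This gives
\[
\ep^{-1}\int_V\varphi\,(b^\ep)^2\le C\ep^{-2}\|u^\ep-u\|_{L^2(V)}.
\]
By the law of large numbers, the integral has a positive limit almost surely.

\smallskip
\emph{Step 2.} We prove (i) for $p<\infty$. Take the periodic field $\a:=\mathrm{Id}+\frac12\cos(2\pi x_1)\,\mathbf e_2\otimes\mathbf e_2$. Affine functions are solutions, so $\ab=\mathrm{Id}$. Let $\varphi\in C_c^\infty(I\times\R^d)$ be supported near an interior point of the face $\{x_2=0\}$ of $V$, and nonzero at that point. Write $c_\ep:=\cos(2\pi x_1/\ep)$ and put
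\[
f:=\ep^{1-1/p}c_\ep\,e^{-x_2/\ep}\varphi,\qquad v:=x_2\varphi.
\]
Then $[f]_p\le C$, and $v$ vanishes on $\partial V$. Testing~\eqref{e.diff2} with $v$ and integrating by parts in $x_2$ yields
\[
-2\int_V(u^\ep-u)(\partial_t+\Delta)v=-\int_Vc_\ep\,\partial_2v\,\partial_2u^\ep=\int_Vc_\ep\,u^\ep\,\partial_2^2v+\ep^{1-1/p}\int_{\{x_2=0\}}c_\ep^2\varphi^2.
\]
The first term on the right is $O(\ep)$, by integration by parts in $x_1$ and the energy estimate. The last integral has a positive limit. Thus $\|u^\ep-u\|_{L^2(V)}\ge c\ep^{1-1/p}$ for small $\ep$.

\smallskip
\emph{Step 3.} We prove (ii). On the cells of the grid $(d+1)^{-1}\Z^{1+d}$, let $\a$ equal $\mathrm{Id}$ or $2\,\mathrm{Id}$, independently and with equal probabilities. Let $\psi=\partial_1\psi_0$, with $\psi_0\in C_c^\infty(\cu_1)$ and $\psi(0,\cdot)\neq0$. Let $x_0$ be the center of $U$, and put
\[
f(t,x):=\rho^{\nu-D/2}\psi\big(\rho^{-2}(t+\tfrac14),\rho^{-1}(x-x_0)\big).
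\]
Then $[f]_p\le C$. We undo this change of variables, divide by $\rho^{\nu-D/2}$, and regard the solutions as functions on $W:=(0,1)\times(-1,1)^d$. For $j=1,2$, let $E_j$ be the event that the rescaled coefficients equal $j\,\mathrm{Id}$ on $W$. Then $\P[E_j]\ge\exp(-C(\rho/\ep)^D)$. If $u_j$ is the rescaling of $u^\ep$ for any realization in $E_j$, then
\[
\int_Wu_j\,(\partial_t+j\Delta)\phi=-\int\psi(0,x)\phi(0,x)\,dx\qquad\text{for all }\phi\in C_c^\infty(\cu_1).
\]
Choosing $\phi=(\partial_t+(3-j)\Delta)\psi$ and subtracting, we find
\[
\int_W(u_1-u_2)(\partial_t+\Delta)(\partial_t+2\Delta)\psi=\int|\nabla\psi(0,x)|^2\,dx>0.
\]
Hence $\|u_1-u_2\|_{L^2(W)}\ge c$. As $u$ is deterministic, it follows that $\|u^\ep-u\|_{L^2(V)}\ge c\rho^\nu$ throughout at least one of the two events.
\end{proof}

\appendix
\section{Boundary layer estimates}\label{s.app}

The estimates collected here involve only $\LL$, which a linear change of variables turns into the Laplacian. Write $\delta_U:=\dist(\cdot,\partial U)$ and $U_\rho:=U\cap\{\delta_U<\rho\}$. For $y\in\partial U$, let $\NN g(y):=\sup\{|g(x)|:x\in U,\ |x-y|<C_U\delta_U(x)\}$, where $C_U$ is large. We need three classical facts about solutions of $\LL g=0$ in a bounded Lipschitz domain.
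\begin{enumerate}
\item[(H1)] For every $q_0\ge2$ close enough to $2$, a solution $g\in H^1(U)$ satisfies $\|\NN(\nabla g)\|_{L^{q_0}(\partial U)}\le C\|g\|_{W^{1,q_0}(\partial U)}$. See~\cite{Ve,DK}, and~\cite{MT} for domains of general topology.
\item[(H2)] $\int_U\delta_U|\nabla g|^2\le C\|\NN g\|_{L^2(\partial U)}^2$. See~\cite{D1} or~\cite[Theorem 4.1]{JK}.
\item[(H3)] For $G\in C_c^\infty(U;\R^d)$,
\[
\Big|\int_U\nabla g\cdot G\Big|\le C\|\NN g\|_{L^2(\partial U)}\Big(\|\NN G\|_{L^2(\partial U)}^2+\int_U\delta_U|\nabla G|^2\Big)^{1/2}.
\]
This is Dahlberg's bilinear estimate combined with (H2). See~\cite{D2} and~\cite[Theorem 2.1]{Sh2}.
\end{enumerate}
Fix such a $q_0\in(2,2+2/d]$. For $g\in H^1(U)$, the trace inequalities on translates of the boundary give
\begin{equation}\label{e.trace}
\|g\|_{L^{q_0}(U_\rho)}\le C\rho^{1/q_0}\|g\|_{H^1(U)},\qquad\|g\|_{L^2(U_\rho)}^2\le C\rho\|g\|_{L^2(U)}\|g\|_{H^1(U)}.
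\end{equation}
Define
\begin{equation}\label{e.sharp}
\|v\|_\sharp:=\inf\big\{\|v_1\|_{H^2(U)}+\|\NN(\nabla v_2)\|_{L^{q_0}(\partial U)}:v=v_1+v_2,\ \LL v_2=0\big\}.
\end{equation}

\begin{lemma}\label{l.ell}
The following hold for every $\rho>0$.
\begin{enumerate}
\item[(i)] $\|\nabla v\|_{L^{q_0}(U_\rho)}\le C\rho^{1/q_0}\|v\|_\sharp$.
\item[(ii)] If $v\in H^1_0(U)$, then $\|v\|_\sharp\le C\|\LL v\|_{L^2(U)}$ and
\[
\|\nabla v\|^2_{L^2(U_\rho)}\le C\rho\|\nabla v\|_{L^2(U)}\|\LL v\|_{L^2(U)}.
\]
\item[(iii)] If $\chi\in C_c^\infty(U;[0,1])$ and $|\nabla\chi|\le C\rho^{-1}\mathbf 1_{U_\rho}$, then for all $i,j,k$,
\[
\Big|\int_U\partial_k(\chi\,\partial_iv)\,\partial_jw\Big|\le C\|v\|_\sharp\|w\|_\sharp.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use~\eqref{e.trace} for $\nabla v_1$ and the definition of $\NN$ for $\nabla v_2$.

For the first part of (ii), let $v_1$ be the Newtonian potential of $\mathbf 1_U\LL v$. Its norms in $H^2(U)$ and $W^{1,q_0}(\partial U)$ are at most $C\|\LL v\|_{L^2(U)}$, and (H1) applies to $v-v_1$. For the second part we follow Savar\'e~\cite{Sa}. Since $\|\nabla v\|_{L^2}\le C\|\LL v\|_{L^2(U)}$, we may assume that $\rho$ is small. Extend $v$ by zero. Let $\omega\ge0$ be a smooth cutoff for a boundary chart with outward vertical direction $e$, and put $v_h:=v(\cdot+he)$. With $\mathbf s$ the symmetric part of $\ab$ and $Q(\xi):=\xi\cdot\mathbf s\xi$,
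\[
\int\omega\,Q(\nabla v_h-\nabla v)=\int\omega\big(Q(\nabla v_h)-Q(\nabla v)\big)-2\int\omega\,\mathbf s\nabla v\cdot\nabla(v_h-v).
\]
Translating $\omega$ bounds the first term on the right by $Ch\|\nabla v\|_{L^2}^2$. For small $h>0$ we have $\omega(v_h-v)\in H^1_0(U)$ and $\|v_h-v\|_{L^2}\le h\|\nabla v\|_{L^2}$. Integration by parts therefore bounds the second term by $Ch\|\nabla v\|_{L^2}\|\LL v\|_{L^2(U)}$. For $h=C\rho$, the function $v_h$ vanishes on $U_\rho\cap\{\omega>0\}$. Summing over the charts completes (ii).

For (iii), decompose $v$ and $w$ as in~\eqref{e.sharp}. The contribution of $w_1$ is bounded after integration by parts. That of $w_2$ is
\[
\int_U\partial_k\chi\,\partial_iv\,\partial_jw_2+\int_U\chi\,\partial_k\partial_iv_1\,\partial_jw_2+\int_U\partial_k(\partial_iv_2)\,\chi\,\partial_jw_2.
\]
The first two integrals are bounded by (i) and H\"older's inequality. For the third, use (H3) with $g=\partial_iv_2$ and $G=\chi\,\partial_jw_2\,\mathbf e_k$. Here $\int_U\delta_U|\nabla G|^2\le C\|\NN(\nabla w_2)\|^2_{L^{q_0}(\partial U)}$, by (H2) and (i).
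\end{proof}

In the remaining statements, $q>2$ is any exponent sufficiently close to $2$.

\begin{lemma}\label{l.interp}
Suppose that $\|b\|_{L^2(I)}\le1$ and that, for almost every $t\in I$ and every $\rho>0$,
\[
\|\Psi(t)\|_{L^2(U)}\le1,\qquad\|\Psi(t)\|_{L^2(U_\rho)}^2\le\rho\,b(t),\qquad\|\Psi(t)\|_{L^{q_0}(U_\rho)}\le\rho^{1/q_0}b(t).
\]
Then $\|\Psi\|_{L^q(V_\rho)}\le C\rho^{1/q}$ for every $\rho>0$.
\end{lemma}

\begin{proof}
We may assume $\rho\le1$. Write $\frac1q=\frac{1-\vartheta}2+\frac\vartheta{q_0}$, and take $q$ so close to $2$ that $q(1+\vartheta)\le4$ and $q\vartheta\le1$. Interpolation gives $\|\Psi(t)\|_{L^q(U_\rho)}^q\le\rho\,b(t)^{q(1+\vartheta)/2}$, whose integral over $I$ is at most $C\rho$. It also gives $\|\Psi(t)\|^q_{L^q(U)}\le b(t)^{q\vartheta}$, whose integral over an interval of length $\rho^2$ is at most $\rho^{2-q\vartheta}\le\rho$.
\end{proof}

\begin{lemma}\label{l.moll}
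Let $\|\Psi\|_{H^1_\pa(V)}\le1$. Then $\|\Psi\|_{L^q(V_\rho)}\le C\rho^{1/q}$. Moreover, there are smooth functions $(\Psi_\rho)_{\rho>0}$ on $\R^{1+d}$ such that, for all $k$,
\[
\|\Psi-\Psi_\rho\|_{L^2(V)}+\rho\|\nabla\Psi_\rho\|_{L^2}+\big\||\Psi_\rho-\Psi_{2\rho}|_{\rho,k}\big\|_{L^2}\le C_k\rho,
\]
and $|\Psi_\rho|_{\rho,k}(z)\le C_k\|\Psi\|_{\uL^1(\cu_\rho(z))}$ whenever $\cu_\rho(z)\subseteq V$.
\end{lemma}

\begin{proof}
By~\cite{Ry}, there is a single linear extension operator which is bounded from $H^s(U)$ to $H^s(\R^d)$ for both $s=1$ and $s=-1$. Apply it at each time, then reflect and cut off in time. This extends $\Psi$ boundedly to $L^2(\R;H^1(\R^d))\cap H^1(\R;H^{-1}(\R^d))$. In particular $\sup_t\|\Psi(t)\|_{L^2}\le C$, so the first assertion follows from~\eqref{e.trace} and Lemma~\ref{l.interp}.

The Fourier transform of the extension satisfies $\int(|\tau|+|\xi|^2)|\widehat\Psi(\tau,\xi)|^2\le C$. Let $\Psi_\rho$ be the convolution of $\Psi$ with the parabolic rescaling of a fixed mollifier in $C_c^\infty(\cu_1)$. The multipliers that produce $\Psi-\Psi_\rho$, $\rho\nabla\Psi_\rho$ and the scaled derivatives of $\Psi_\rho-\Psi_{2\rho}$ are all bounded by $C_k\rho(|\tau|+|\xi|^2)^{1/2}$. Plancherel's theorem gives the display. The pointwise bound follows by differentiating the mollifier.
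\end{proof}

\begin{proposition}\label{p.layer}
Let $p\in(2,\infty]$, and let $q>2$ be close enough to $2$, depending also on $p$. Suppose that $(\partial_t-\LL)u=F$ in $V$ and $u=f$ on $\partial_\sqcup V$, with $[f]_p+\|F\|_{L^2(V)}\le1$. Then
\[
\|\nabla u\|_{L^q(V_\rho)}\le C\rho^{\frac1q-\frac1p}\qquad\text{for all }\rho>0.
\]
If $p=\infty$, then also $\int_I\|u(t)\|_\sharp^2\,dt\le C$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $(\partial_t-\LL)v=g$, with zero lateral data and initial value $v_0\in H^1_0(U)$. Put $\Gamma:=\|g\|_{L^2(V)}+\|\nabla v_0\|_{L^2(U)}$. Expansion in Dirichlet eigenfunctions gives
\[
\|\LL v\|_{L^2(V)}+\sup_{t\in I}\|\nabla v(t)\|_{L^2(U)}\le C\Gamma.
\]
By Lemmas~\ref{l.ell} and~\ref{l.interp}, $v/\Gamma$ satisfies both conclusions for $p=\infty$. We also have
\begin{equation}\label{e.mult}
\|\nabla v\|^2_{L^2(V_\rho)}\le C\rho\,\Gamma\,\|\nabla v\|_{L^2(V)}.
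\end{equation}
For the lateral layer, this is Lemma~\ref{l.ell}(ii). For the two time layers, take the geometric mean of the bounds $C\rho^2\Gamma^2$ and $\|\nabla v\|^2_{L^2(V)}$.

\smallskip
\emph{Step 2.} Let $p=\infty$. If $\|f\|_{H^{2,1}}\le1$, apply Step 1 to $u-f$ and Lemma~\ref{l.moll} to $\nabla f$. If $\|f\|_{W^{1,\infty}}\le1$, let $\tilde f(t)$ solve $\LL\tilde f(t)=0$ with the boundary values of $f(t)$. Then $\|\tilde f(t)\|_\sharp\le C$ by (H1), so $\tilde f$ satisfies both conclusions by Lemma~\ref{l.ell}(i). The maximum principle gives $|\partial_t\tilde f|\le C$. Step 1 therefore applies to $u-\tilde f$ with $\Gamma\le C$.

\smallskip
\emph{Step 3.} Let $p<\infty$. By Step 1 we may assume $F=0$. Define $\mathcal SG:=\nabla v$, where $(\partial_t-\LL)v=\nabla\cdot G$ with zero data. Since $\partial_tf$ is the divergence of an $L^p$ field, $\nabla u=\nabla f+\mathcal SG_0$ for some $G_0$ with $\|G_0\|_{L^p(V)}\le C$. We claim that if $G=0$ in $V_\sigma$ and $\rho\le\sigma$, then
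\begin{equation}\label{e.offdiag}
\|\mathcal SG\|_{L^2(V_\rho)}\le C(\rho/\sigma)^{1/2}\|G\|_{L^2(V)}.
\end{equation}
Normalize $\|G\|_{L^2}=1$. The energy estimate gives $\|\nabla v\|_{L^2(V)}+\sup_t\|v(t)\|_{L^2(U)}\le C$, and hence $\|v\|_{L^2(V_\sigma)}\le C\sigma$. Let $\omega$ equal $1$ in $V_{\sigma/2}$ and $0$ in $V\setminus V_\sigma$, with $|\omega|_{\sigma,2}\le C$. Then $\|\nabla(\omega v)\|_{L^2}\le C$ and $\|(\partial_t-\LL)(\omega v)\|_{L^2}\le C/\sigma$. Applying~\eqref{e.mult} to $\omega v$ proves~\eqref{e.offdiag} for $\rho\le\sigma/2$. For larger $\rho$, it is the energy estimate.

By Riesz-Thorin interpolation with (A3), the bound~\eqref{e.offdiag} holds in $L^q$ with exponent $\frac12-\frac1{2p}$ in place of $\frac12$, provided that $q<p$ is close enough to $2$. Split $G_0$ into its restrictions to $V_\rho$ and to the sets $V_{2\sigma}\setminus V_\sigma$ with $\sigma\in\rho2^\N$. By H\"older's inequality, $\|G_0\|_{L^q(V_\sigma)}+\|\nabla f\|_{L^q(V_\sigma)}\le C\sigma^{1/q-1/p}$. Therefore
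\[
\|\nabla u\|_{L^q(V_\rho)}\le C\sum_{\sigma\in\rho2^\N}\Big(\frac\rho\sigma\Big)^{\frac12-\frac1{2p}}\sigma^{\frac1q-\frac1p}\le C\rho^{\frac1q-\frac1p}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABM} S. Armstrong, A. Bordas and J.-C. Mourrat. Quantitative stochastic homogenization and regularity theory of parabolic equations. \emph{Anal. PDE} 11 (2018). Numbering as in arXiv:1705.07672.

\bibitem{AK1} S. Armstrong and T. Kuusi. Elliptic homogenization from qualitative to quantitative. arXiv:2210.06488.

\bibitem{AK2} S. Armstrong and T. Kuusi. Renormalization group and elliptic homogenization in high contrast. arXiv:2405.10732.

\bibitem{AKM1} S. Armstrong, T. Kuusi and J.-C. Mourrat. The additive structure of elliptic homogenization. \emph{Invent. Math.} 208 (2017).

\bibitem{AKM2} S. Armstrong, T. Kuusi and J.-C. Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.

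\bibitem{D1} B. Dahlberg. Weighted norm inequalities for the Lusin area integral and the nontangential maximal functions for functions harmonic in a Lipschitz domain. \emph{Studia Math.} 67 (1980).

\bibitem{D2} B. Dahlberg. Poisson semigroups and singular integrals. \emph{Proc. Amer. Math. Soc.} 97 (1986).

\bibitem{DK} B. Dahlberg and C. Kenig. Hardy spaces and the Neumann problem in $L^p$ for Laplace's equation in Lipschitz domains. \emph{Ann. of Math.} 125 (1987).

\bibitem{DGO} M. Duerinckx, A. Gloria and F. Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377 (2020).

\bibitem{DO} M. Duerinckx and F. Otto. Higher-order pathwise theory of fluctuations in stochastic homogenization. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8 (2020).

\bibitem{GS} J. Geng and Z. Shen. Convergence rates in parabolic homogenization with time-dependent periodic coefficients. \emph{J. Funct. Anal.} 272 (2017).

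\bibitem{GX} J. Geng and Q. Xu. Sharp error estimates in stochastic homogenization of parabolic systems with time-dependent coefficients. arXiv:2605.18201.

\bibitem{GO} A. Gloria and F. Otto. The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations. arXiv:1510.08290.

\bibitem{JK} D. Jerison and C. Kenig. The homogeneous and inhomogeneous Dirichlet problem. arXiv:2602.19551.

\bibitem{KLS} C. Kenig, F. Lin and Z. Shen. Convergence rates in $L^2$ for elliptic homogenization problems. \emph{Arch. Ration. Mech. Anal.} 203 (2012).

\bibitem{Lau} A. Lau. Coarse-graining and quantitative stochastic homogenization of parabolic equations in high contrast. arXiv:2604.07528.

\bibitem{MT} M. Mitrea and M. Taylor. Potential theory on Lipschitz domains in Riemannian manifolds: $L^p$, Hardy, and H\"older space results. \emph{Comm. Anal. Geom.} 9 (2001).

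\bibitem{Ry} V. Rychkov. On restrictions and extensions of the Besov and Triebel-Lizorkin spaces with respect to Lipschitz domains. \emph{J. London Math. Soc.} 60 (1999).

\bibitem{Sa} G. Savar\'e. Regularity results for elliptic equations in Lipschitz domains. \emph{J. Funct. Anal.} 152 (1998).

\bibitem{Sh1} Z. Shen. Boundary estimates in elliptic homogenization. \emph{Anal. PDE} 10 (2017).

\bibitem{Sh2} Z. Shen. Commutator estimates for the Dirichlet-to-Neumann map in Lipschitz domains. arXiv:1308.6226.

\bibitem{Su} T. Suslina. Homogenization of the Dirichlet problem for elliptic systems: $L_2$-operator error estimates. \emph{Mathematika} 59 (2013).

\bibitem{Ve} G. Verchota. Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains. \emph{J. Funct. Anal.} 59 (1984).

\bibitem{XZ} Q. Xu and S. Zhou. Quantitative estimates in homogenization of parabolic systems of elasticity in Lipschitz cylinders. arXiv:1705.01479.

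\end{thebibliography}

\end{document}
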